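# Special Lagrangian foliations of K3 surfaces do not exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** Podestà proved that a compact Kähler manifold with a Riemannian foliation by minimal Lagrangian leaves is flat. We show that for special Lagrangian foliations of Calabi–Yau surfaces no transverse hypothesis is needed. In particular, no Ricci-flat K3 surface has a smooth special Lagrangian foliation. This follows from a positivity theorem: on a compact Kähler surface, the canonical class of a foliation by non-rational complex curves is nef, even when the foliation is only $C^\infty$. The proof extends the leafwise Ricci flow to a flow of closed 2-forms and shows that these forms continue to tame the complex structure. We also answer, in all dimensions, the two questions on Riemannian Lagrangian foliations left open in Podestà's paper.

## 1. Introduction

Manifolds are connected. Foliations are nonsingular and of class $C^\infty$.

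### Known results

Which compact Kähler manifolds can be foliated by minimal Lagrangian submanifolds? Hamilton and Kotschick proved that a Kähler metric with a *parallel* Lagrangian foliation is flat (see [P, §1]). Podestà [P] proved flatness for compact manifolds when the leaves are minimal and the foliation is *Riemannian*, that is, the metric is bundle-like. He records two open questions:

- Can compactness be replaced by completeness?
- Without minimality, are there compact examples other than tori? This question is due to Vaisman.

The Riemannian condition is very restrictive. The main examples of minimal Lagrangians are the special Lagrangians of Harvey and Lawson [HL], and their families need not be equidistant. A special Lagrangian *fibration* of a K3 surface must have singular fibres, since the Euler characteristic is 24. For a foliation, whose leaves may be noncompact with arbitrary holonomy, this argument fails.

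Hyperkähler rotation turns a special Lagrangian foliation of a surface into a smooth foliation by complex curves. *Holomorphic* foliations by curves are well understood:

- Brunella classified the nonsingular ones on surfaces [Br1].
- Positivity of their canonical bundle is due to Miyaoka, McQuillan and Brunella (see [Br2]).
- There are none on K3 surfaces, by the Baum–Bott formula (see [AG, §3.2.3]).

A smooth foliation by complex curves need not be holomorphic. A local example is the family of lines $w=s+z\bar s$, $s\in\mathbb C$, over $|z|<1$. The defect is measured by the twist tensor of Bedford and Kalka [BK]. When it is nonzero, the tangent line bundle is not a holomorphic subbundle, and the results above do not apply.

### New results

A *Calabi–Yau surface* is a Kähler surface $(M,g,J,\omega)$ with a nonzero parallel holomorphic 2-form $\Omega$. A foliation by surfaces is *special Lagrangian* if $\omega$ and $\operatorname{Im}\Omega$ vanish on its leaves.

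**Theorem A.**

1. *A compact Calabi–Yau surface with a special Lagrangian foliation is a flat torus. In particular, no Ricci-flat K3 surface has such a foliation.*
2. *Let a compact Kähler surface of constant scalar curvature carry a foliation by minimal Lagrangian leaves. If the foliation has no nonconstant smooth first integral (for instance, if some leaf is dense), then the metric is flat.*

The foliation itself need not be parallel, or even Riemannian. On a product of elliptic curves, $dw=\wp(z)\,dz$ defines a nonsingular foliation, which becomes special Lagrangian after rotation. So Theorem A cannot be proved by forcing the second fundamental form to vanish, as in [P].

We deduce it from the next theorem. For a foliation $\mathcal F$ by complex curves, let $T_{\mathcal F}$ be its tangent complex line bundle, and put $K_{\mathcal F}=-c_1(T_{\mathcal F})\in H^2(X,\mathbb R)$. A real 2-form $\omega$ *tames* $J$ if $\omega(v,Jv)>0$ for all $v\ne0$.

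**Theorem B.** *Let $(X,J,\omega_0)$ be a compact Kähler surface. Let $\mathcal F$ be a smooth, not necessarily holomorphic, foliation of $X$ by complex curves, none of which is a sphere. Then for every $t\ge0$ the class $[\omega_0]+2\pi tK_{\mathcal F}$ contains a symplectic form taming $J$. Consequently*
$$K_{\mathcal F}^2\ge0\qquad\text{and}\qquad K_{\mathcal F}\cdot[\Theta]\ge0$$
*for every closed positive $(1,1)$-current $\Theta$.*

**Corollary C.** *No K3 surface or Enriques surface has a smooth foliation by complex curves.*

The obstruction is not topological. The K3 lattice contains classes of square $-24$, so the tangent bundle of a K3 surface splits smoothly into complex line bundles. By Thurston [T], the resulting plane fields are homotopic to foliations.

Our last result settles the two questions from [P]. Its proof is short and rests on classical work of Yau and Calabi.

**Theorem D.** *Let $(M,g,J)$ be a Kähler manifold of any dimension with a Riemannian Lagrangian foliation.*

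1. *If $M$ is compact, its Kähler class contains a flat metric, so $M$ is finitely covered by a complex torus. Moreover, $g$ is flat if its scalar curvature is constant.*
2. *If $g$ is complete and the leaves are minimal, then $g$ is flat.*

We remove the Riemannian hypothesis only in complex dimension two. We do not decide whether a K3 surface can have a Lagrangian foliation that is not special.

### Method

For holomorphic fibrations with compact fibres, Berman [Be] showed that the relative Kähler–Ricci flow preserves positivity on the total space in the canonically polarized case. He used a parabolic version of an equation of Schumacher [S]. We follow this idea, with two new difficulties.

First, the leaves are noncompact, so long-time existence and transverse smoothness need proof (§2). Second, the flow does not preserve the type $(1,1)$, and the source term in the analogue of Berman's equation has no sign (§3). The key is identity (4.3). It shows that the $(0,2)$-part created by the flow exactly compensates for the negative term, leaving a sum of squares.

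## 2. The Ricci flow along the leaves

In this section $X$ is a compact manifold with an oriented two-dimensional foliation and a smooth metric along the leaves. In a leafwise conformal coordinate $z$, write the area form as $i\rho_0\,dz\wedge d\bar z$. Put
$$L=\rho_0^{-1}\partial_z\partial_{\bar z},\qquad k=\rho_0^{-1}(\log\rho_0)_{z\bar z}.$$
Then $2L$ is the leafwise Laplacian and $-k$ is the Gaussian curvature of the leaves. "Smooth" always means smooth in all directions of $X$.

**Lemma 2.1.**

(a) *For $u_0\in C^\infty(X)$, the problem $\partial_te^u=Lu+k$, $u(0)=u_0$, has a smooth solution on $X\times[0,T]$, where $T=\min e^{u_0}/(1+2\max|k|)$.*

(b) *Consider a linear equation $\partial_ts=\mathcal Ps+f$ for sections of a vector bundle, with smooth coefficients on $X\times[0,T]$. Suppose that $\mathcal P$ differentiates only along the leaves and has scalar principal part $\beta L$, with $\beta>0$. Then every smooth initial value has a unique smooth solution on $X\times[0,T]$.*

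*Proof.* In (b) we may assume the bundle is trivial, by adding a complementary bundle with an uncoupled leafwise heat equation. Uniqueness follows from the maximum principle for the squared norm of the difference of two solutions.

For existence, replace $L$ by $L_\epsilon=L+\epsilon\Delta_X$, where $\Delta_X$ is a Riemannian Laplacian on $X$ and $0<\epsilon\le1$. We prove estimates independent of $\epsilon$.

Call a vector field *admissible* if it has the form $V+\sqrt\epsilon\,W$, where $V,W$ are fixed smooth fields and $V$ is tangent to the leaves. Call a family of functions on $X\times[0,T]$ *controlled* if it is bounded uniformly in $\epsilon$, and so is each of its iterated derivatives by $\partial_t$ and admissible fields.

In a foliated chart $(z,x)$, substitute $x=x_0+\sqrt\epsilon\,\tilde x$. On balls of fixed size in $(z,\tilde x)$, the operator $L_\epsilon$ is uniformly elliptic with coefficients bounded in every $C^r$, uniformly in $\epsilon$ and $x_0$. Being controlled means having uniform $C^r$ bounds, for every $r$, in these coordinates and $t$. We use the following fact.

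$(*)$ Suppose a smooth vector-valued $U$ has fixed smooth initial value and satisfies
$$\partial_tU=\beta L_\epsilon U+\sum_iA_iZ_iU+BU+R.$$
Suppose the $Z_i$ are admissible, $\beta,A_i,B,R$ are controlled, and the scalar $\beta$ has a uniform positive lower bound. Then $U$ is controlled.

Indeed, the gradient term in $L_\epsilon|U|^2$ absorbs the terms $Z_iU$, so
$$(\partial_t-\beta L_\epsilon)|U|^2\le C(1+|U|^2).$$
The maximum principle bounds $U$. Local Schauder estimates in the rescaled charts, valid up to $t=0$, then give $(*)$. See [Li] for the standard parabolic estimates used here.

In case (b), the regularized equation is strictly parabolic, and its solution is controlled by $(*)$.

In case (a), the regularized equation is $\partial_tu=e^{-u}(L_\epsilon u+k)$. The maximum principle gives
$$\min e^{u_0}-t\max|k|\le e^u\le\max e^{u_0}+t\max|k|.$$
So $u$ is uniformly bounded for $t\le T$. The Krylov–Safonov and Schauder estimates in the rescaled charts show that the solution exists on $[0,T]$ and is controlled.

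It remains to bound transverse derivatives. Write $u$ for the regularized solution in either case. Choose fields $W_1,\dots,W_r$ spanning $TX$, and write $W_I=W_{i_1}\cdots W_{i_j}$ for $|I|=j$.

The operator $L_\epsilon$ is a sum of products of at most two admissible fields. Hence $[W_I,L_\epsilon]$ is a sum of operators $W_{I'}$ and $ZW_{I'}$ with controlled coefficients, where $|I'|\le j$ and $Z$ is admissible. Suppose $W_{I'}u$ is controlled for all $|I'|<j$. Applying $W_I$ to the equation and using the Leibniz rule shows that $U=(W_Iu)_{|I|=j}$ satisfies a system of the form $(*)$. By induction, every $W_Iu$ is controlled.

Thus all derivatives are bounded uniformly in $\epsilon$. A subsequence converges smoothly to a solution as $\epsilon\to0$. ∎

We use a theorem of Ghys [G]. *Let an oriented two-dimensional foliation of a compact manifold have a smooth leafwise metric and no spherical leaf. Then the Gaussian curvature of the leaves has nonpositive integral against every harmonic measure.* Here a probability measure $\mathfrak m$ is harmonic if $\int L\psi\,d\mathfrak m=0$ for all $\psi$. By mollification in foliated charts, it suffices to test smooth $\psi$.

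**Proposition 2.2.** *If no leaf is a sphere, there is a smooth family of leafwise area forms $i\rho\,dz\wedge d\bar z$, defined for all $t\ge0$, with*
$$\partial_t\rho=(\log\rho)_{z\bar z},\qquad\rho(0)=\rho_0.\tag{2.1}$$

*Proof.* With $\rho=e^u\rho_0$, the equation is $\partial_te^u=Lu+k$, $u(0)=0$. By repeated use of Lemma 2.1(a), it suffices to show that a solution on $[0,T)$, with $T<\infty$, is bounded below.

Fix $S>T$. We claim that some smooth $\psi$ satisfies
$$\eta:=1+Sk+L\psi>0.$$
Otherwise the affine space of such functions $\eta$ misses the open cone of positive functions in $C^0(X)$. The Hahn–Banach theorem then gives a harmonic measure $\mathfrak m$ with $1+S\int k\,d\mathfrak m\le0$. This contradicts Ghys's theorem.

We now use a standard device from the Kähler–Ricci flow (compare [TZ]). Put $\varphi=\int_0^tu\,dt$, so that $e^u=1+tk+L\varphi$. The function
$$G=(S-t)u+\varphi+t-\psi$$
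satisfies
$$e^u\partial_tG-LG=(S-t)k+e^u-L\varphi+L\psi=\eta>0.$$
By the minimum principle, $G\ge-\max\psi$. Also $e^u\le1+t\max|k|$, so $\varphi$ is bounded above. Hence $u\ge-C/(S-T)$. ∎

## 3. A flow of closed two-forms

In §§3–4 we assume the hypotheses of Theorem B. Let $N=TX/T\mathcal F$.

### Coordinates

Near any point, choose holomorphic coordinates $(z,w)$ on $X$ with $dz\neq0$ on the leaves. Choose also independent real first integrals $x^1,x^2$ of $\mathcal F$. Then $(z,x^1,x^2)$ is a foliated chart. All partial derivatives refer to such charts, and $\partial_j=\partial/\partial x^j$.

The leaves are complex, so $w_{\bar z}=0$. The numbers $\partial_1w,\partial_2w$ are linearly independent over $\mathbb R$. Put
$$\lambda=\partial_2w/\partial_1w,\qquad y=\operatorname{Im}\lambda,$$
and order $x^1,x^2$ so that $y>0$. Then
$$\lambda_{\bar z}=0,\qquad T^{0,1}X=\operatorname{span}(\partial_{\bar z},\bar Y),\qquad\bar Y=\partial_2-\lambda\partial_1.\tag{3.1}$$
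Since $-i\,dx^1\wedge dx^2(Y,\bar Y)=2y$, the form $dx^1\wedge dx^2$ gives the complex orientation of $N$. Changes of chart have the form $z'=Z(z,x)$, $x'=x'(x)$, with $Z_{\bar z}=0$.

### Forms positive on the leaves

Let $\omega$ be a real 2-form that is positive on the leaves. The $\omega$-orthogonal complement $H$ of $T\mathcal F$ is spanned by fields
$$V_j=\partial_j+a_j\partial_z+\bar a_j\partial_{\bar z},\qquad j=1,2.$$
With $\zeta=dz-\sum a_j\,dx^j$, we have
$$\omega=i\rho\,\zeta\wedge\bar\zeta+c\,dx^1\wedge dx^2,\qquad\rho>0.\tag{3.2}$$
Define
$$\ell=\log\rho,\quad\Delta=\rho^{-1}\partial_z\partial_{\bar z},\quad\mu_j=(a_j)_{\bar z},\quad b=V_1a_2-V_2a_1,$$
$$\delta_j=V_j\ell+(a_j)_z+(\bar a_j)_{\bar z}.$$
The brackets of the frame are
$$[\partial_z,V_j]=(a_j)_z\partial_z+\bar\mu_j\partial_{\bar z},\qquad[V_1,V_2]=b\,\partial_z+\bar b\,\partial_{\bar z},$$
and their conjugates. They give
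$$d\omega(V_j,\partial_z,\partial_{\bar z})=i\rho\,\delta_j,\qquad d\omega(\partial_{\bar z},V_1,V_2)=c_{\bar z}-i\rho b.\tag{3.3}$$
The function $\delta_j$ is the logarithmic derivative of the leafwise area form along $V_j$. So $\sum\delta_j\,dx^j$ is a global section of $N^*$, depending only on $\rho$ and $H$.

The pair $(\rho,H)$ defines a connection on $T_{\mathcal F}$. Along the leaves it is the Chern connection. Along $H$ it is given by $\nabla_{V_j}s=dz([V_j,s])\,\partial_z$, the leafwise $(1,0)$-part of the bracket. In the frame $\partial_z$ its connection form is
$$\alpha=\ell_z\,\zeta-\sum(a_j)_z\,dx^j.$$
Thus $\kappa=-i\,d\alpha$ is a global closed form representing $2\pi K_{\mathcal F}$. Since $\alpha+\bar\alpha=d\ell-\sum\delta_j\,dx^j$, the form $\kappa$ is real when $\delta_1=\delta_2=0$.

Evaluating $d\alpha$ on the frame gives
$$\begin{aligned}
\kappa(\partial_z,\partial_{\bar z})&=i\,\ell_{z\bar z},\\
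\kappa(\partial_{\bar z},V_j)&=i\big((\mu_j)_z+\ell_z\mu_j\big),\\
\kappa(V_1,V_2)&=i(b_z+\ell_zb)+2\operatorname{Im}(\bar\mu_1\mu_2).
\end{aligned}\tag{3.4}$$
The last line uses
$$b_z=V_1\big((a_2)_z\big)-V_2\big((a_1)_z\big)+\bar\mu_1\mu_2-\bar\mu_2\mu_1.$$

**Proposition 3.1.** *There is a smooth family $\omega_t$, $t\ge0$, of closed real 2-forms, positive on the leaves, which starts at $\omega_0$ and satisfies $\partial_t\omega_t=\kappa(\omega_t)$. In particular $[\omega_t]=[\omega_0]+2\pi tK_{\mathcal F}$. Its components satisfy*
$$\partial_t\rho=\ell_{z\bar z},\qquad\rho\,\partial_ta_j=(\mu_j)_z+\ell_z\mu_j,\tag{3.5}$$
$$(\partial_t-\Delta)c=2\operatorname{Im}(\bar\mu_1\mu_2).\tag{3.6}$$

*Proof.* Take $\rho$ from Proposition 2.2, starting at the restriction of $\omega_0$ to the leaves.

Next we solve the second equation in (3.5). Under $z'=Z(z,x)$ we have
$$a_j'=\partial_jZ+Z_za_j,\qquad\mu_j'=\mu_jZ_z/\overline{Z_z},\qquad\rho'=\rho/|Z_z|^2.$$
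So both $\partial_ta_j$ and $\rho^{-2}(\rho\mu_j)_z$ are multiplied by $Z_z$. A change of $x$ acts on the index $j$ by a leafwise constant matrix. The equation is therefore a global linear equation for the section $\sum(a_j-a_j(0))\,dx^j\otimes\partial_z$ of $\operatorname{Hom}_{\mathbb R}(N,T_{\mathcal F})$, with principal part $\Delta$. Lemma 2.1(b) solves it for all time.

We check that $\delta_j$ stays zero. By (3.5),
$$\partial_t(\rho a_j)=\big(\ell_za_j+(a_j)_z\big)_{\bar z}.$$
Since $\rho\delta_j=\partial_j\rho+(\rho a_j)_z+(\rho\bar a_j)_{\bar z}$, it follows that
$$\partial_t(\rho\,\delta_j)=(\delta_j)_{z\bar z}.$$
Initially $\delta_j=0$, by (3.3). Uniqueness in Lemma 2.1(b) gives $\delta_j=0$ for all $t$.

The forms $\kappa_t$ defined by $(\rho(t),H(t))$ are therefore real and closed. Set
$$\omega_t=\omega_0+\int_0^t\kappa_s\,ds.$$
The form $\partial_t(i\rho\,\zeta\wedge\bar\zeta)$ takes the values $i\partial_t\rho$, $i\rho\,\partial_ta_j$ and $0$ on the pairs $(\partial_z,\partial_{\bar z})$, $(\partial_{\bar z},V_j)$ and $(V_1,V_2)$ respectively. By (3.4), (3.5) and reality,
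$$\kappa_t-\partial_t(i\rho\,\zeta\wedge\bar\zeta)=\kappa_t(V_1,V_2)\,dx^1\wedge dx^2.$$
Hence $\omega_t$ has the form (3.2) with the given $\rho$ and $a_j$, and $\partial_tc=\kappa_t(V_1,V_2)$.

Finally, $\omega_t$ is closed, so $i\rho b=c_{\bar z}$ by (3.3). Thus $i(b_z+\ell_zb)=\Delta c$, and (3.4) gives (3.6). ∎

## 4. The flow preserves taming

The right side of (3.6) has no sign. So far we have used only the complex structures of the leaves. We now use the complex structure of $X$, through (3.1). Put
$$\xi=a_2-\lambda a_1=-\zeta(\bar Y),\qquad h=\rho/y,\qquad P=2c-h|\xi|^2.$$
The function $\xi$ measures the $(0,2)$-part of $\omega$. For a $(1,0)$-vector $v=\beta\partial_z+\gamma Y$, formula (3.2) gives
$$-i\,\omega(v,\bar v)=\rho|\zeta(v)|^2-\rho|\gamma\xi|^2+2yc|\gamma|^2=\rho|\zeta(v)|^2+yP|\gamma|^2.\tag{4.1}$$
Therefore **$\omega$ tames $J$ if and only if $P>0$.**

The minimum of (4.1) over $\beta$ equals $-\frac i2P\,dx^1\wedge dx^2(v,\bar v)$. So $P\,dx^1\wedge dx^2$ is a global section of $\Lambda^2N^*$.

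Define
$$\tau=\frac{\lambda_z}{2iy},\qquad m=\mu_2-\bar\lambda\mu_1,\qquad\nu=\mu_2-\lambda\mu_1,\qquad Df=f_z+(\log h)_zf.$$
Here $\tau$ represents the twist tensor. Since $\lambda_{\bar z}=0$, we have
$$\nu=\xi_{\bar z},\qquad(\log h)_z=\ell_z-\tau,\qquad(\log h)_{z\bar z}=\ell_{z\bar z}+|\tau|^2.\tag{4.2}$$

**Proposition 4.1.** *Along the flow,*
$$(\partial_t-\Delta)P=\frac1y\Big(|m-\bar\tau\xi|^2+|D\xi|^2\Big).\tag{4.3}$$

*Proof.* Expanding the squares gives $|m|^2-|\nu|^2=4y\operatorname{Im}(\bar\mu_1\mu_2)$. So (3.6) reads
$$(\partial_t-\Delta)(2c)=\frac{|m|^2-|\nu|^2}{y}.\tag{4.4}$$

The function $\lambda$ does not depend on $t$. Using (3.5), (4.2) and $m=\nu+2iy\mu_1$, we get
$$\rho\,\partial_t\xi=\nu_z+\ell_z\nu+\lambda_z\mu_1=D\nu+\tau\nu+2iy\tau\mu_1=D\nu+\tau m.$$
Hence
$$\rho\,\partial_t\big(h|\xi|^2\big)=h\Big(\ell_{z\bar z}|\xi|^2+2\operatorname{Re}\big((D\nu+\tau m)\bar\xi\big)\Big).$$

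On the other hand,
$$(h|\xi|^2)_{\bar z}=h\big(\nu\bar\xi+\xi\,\overline{D\xi}\big),\qquad(D\xi)_{\bar z}=D\nu+(\log h)_{z\bar z}\,\xi.$$
Differentiating the first identity in $z$ and using the second gives
$$\big(h|\xi|^2\big)_{z\bar z}=h\Big(|\nu|^2+|D\xi|^2+2\operatorname{Re}(\bar\xi\,D\nu)+\big(\ell_{z\bar z}+|\tau|^2\big)|\xi|^2\Big).$$
Subtracting and dividing by $\rho$,
$$(\partial_t-\Delta)\big(h|\xi|^2\big)=\frac1y\Big(2\operatorname{Re}(\tau m\bar\xi)-|\nu|^2-|D\xi|^2-|\tau\xi|^2\Big).\tag{4.5}$$

Now subtract (4.5) from (4.4). The terms $|\nu|^2$ cancel, and
$$|m|^2-2\operatorname{Re}(\tau m\bar\xi)+|\tau\xi|^2=|m-\bar\tau\xi|^2.\qquad∎$$

### Proof of Theorem B

Fix a smooth positive section $\sigma\,dx^1\wedge dx^2$ of $\Lambda^2N^*$. Then $p=P/\sigma$ is a smooth function on $X\times[0,\infty)$, positive at $t=0$. By (4.3),
$$\partial_tp\ge\Delta p+2\rho^{-1}\operatorname{Re}\big((\log\sigma)_{\bar z}\,p_z\big)+qp,\qquad q=\Delta\sigma/\sigma.$$
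The function $q$ is globally defined, because a change of chart multiplies $\sigma$ by a leafwise constant.

Fix $T$ and choose $A>\max_{X\times[0,T]}|q|$. Suppose $e^{At}p$ reaches the value $\frac12\min p(\cdot,0)$ for the first time at $(x_0,t_0)$, with $t_0\le T$. At this point $\partial_t(e^{At}p)\le0$, $p_z=0$ and $\Delta p\ge0$. But the inequality above gives
$$\partial_t(e^{At}p)\ge(A+q)e^{At}p>0,$$
a contradiction. So $P>0$, and $\omega_t$ tames $J$ for all $t$.

Taming forms are nondegenerate, so $\omega_t^2>0$ by continuity in $t$. Their $(1,1)$-parts are positive, so they pair nonnegatively with positive $(1,1)$-currents. Thus
$$\big([\omega_0]+2\pi tK_{\mathcal F}\big)^2>0,\qquad\big([\omega_0]+2\pi tK_{\mathcal F}\big)\cdot[\Theta]\ge0$$
for all $t\ge0$. Letting $t\to\infty$ completes the proof. ∎

## 5. Proofs of Corollary C and Theorem A

Let $X$ be a compact Kähler surface with $c_1(X)=0$ in real cohomology, and let $\mathcal F$ be a smooth foliation by complex curves.

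No leaf is a sphere. Indeed, the normal bundle of a leaf carries the flat Bott connection. A spherical leaf $C$ would therefore have trivial normal bundle, giving $c_1(X)\cdot C=2$.

So Theorem B applies. As smooth complex bundles, $TX\cong T_{\mathcal F}\oplus N$. Hence $c_1(N)=K_{\mathcal F}$, and
$$\chi(X)=c_1(T_{\mathcal F})\cdot c_1(N)=-K_{\mathcal F}^2\le0.\tag{5.1}$$

**Proof of Corollary C.** K3 and Enriques surfaces are Kähler, have real $c_1=0$, and have Euler characteristics $24$ and $12$. This contradicts (5.1). ∎

**Proof of Theorem A(1).** Rescale $\Omega$ by a positive constant so that $(\omega,\operatorname{Re}\Omega,\operatorname{Im}\Omega)$ is a hyperkähler triple. Let $I$ be the parallel complex structure with Kähler form $\operatorname{Re}\Omega$. Its holomorphic 2-form is $\operatorname{Im}\Omega+i\omega$. A real 2-plane on which this form vanishes is an $I$-complex line. So the leaves are complex curves in $(M,I)$, and (5.1) gives $\chi(M)\le0$.

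For a Ricci-flat four-manifold, the Chern–Gauss–Bonnet formula expresses $\chi(M)$ as a positive multiple of $\int|\mathrm{Rm}|^2$. Hence $g$ is flat, and $M=\mathbb C^2/\Gamma$, where the linear parts of $\Gamma$ lie in $SU(2)$. A nontrivial element of $SU(2)$ does not have eigenvalue $1$, so an affine map with that linear part has a fixed point. Since $\Gamma$ acts freely, it consists of translations. ∎

**Proof of Theorem A(2).** A Lagrangian foliation gives $TM\cong T\mathcal F\otimes\mathbb C$, so $c_1(M)=0$ in real cohomology. Constant scalar curvature makes the Ricci form harmonic. It is also exact, so $g$ is Ricci-flat.

Suppose $g$ is not flat. By the classification of compact Ricci-flat Kähler surfaces, $M$ has a finite Galois cover $\tilde M$ which is a K3 surface. Orient the lifted foliation and write
$$\Omega|_{T\mathcal F}=e^{i\theta}\,d\mathrm{vol}_{\mathcal F},$$
with $\Omega$ normalized as above. Since $\tilde M$ is simply connected, $\theta$ is a smooth real function on $\tilde M$. Minimality says that $\theta$ is constant on each leaf [HL].

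The elementary symmetric functions of the deck translates of $\theta$ descend to first integrals on $M$, so they are constant. Hence $\theta$ takes finitely many values and is constant. The lifted foliation is then special Lagrangian for $e^{-i\theta}\Omega$, contradicting (1). ∎

## 6. Proof of Theorem D

Let $n=\dim_{\mathbb C}M$, $\mathcal V=T\mathcal F$, $N=TM/\mathcal V$ and $\omega=g(J\cdot,\cdot)$.

### Part (1)

We have $TM\cong\mathcal V\otimes\mathbb C$ and $\mathcal V\cong N^*$. So $c_1(M)=0$ and $c_2(M)=-p_1(N)$ in real cohomology. The case $n=1$ is immediate, so let $n\ge2$.

We use the mechanism of the Bott–Pasternack vanishing theorem [Pa]. Let $\mathcal I$ be the ideal of forms generated by sections of $N^*$, so that $\mathcal I^{n+1}=0$. The leaves are Lagrangian, so $\omega\in\mathcal I$. The transverse Levi-Civita connection on $N$ is locally pulled back from the space of leaves, so its first Pontryagin form lies in $\mathcal I^4$. The product of this form with $\omega^{n-2}$ lies in $\mathcal I^{n+2}=0$. Therefore
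$$c_2(M)\cdot[\omega]^{n-2}=0.$$

By Yau's theorem [Y], the class $[\omega]$ contains a Ricci-flat Kähler metric. For any such metric, Chern–Weil theory expresses $c_2\cdot[\omega]^{n-2}$ as a positive multiple of $\int|\mathrm{Rm}|^2$. So this metric is flat, and Bieberbach's theorem gives a finite cover by a complex torus.

If $g$ has constant scalar curvature, it is itself Ricci-flat, as in §5, and hence flat. ∎

The finite cover cannot be omitted. The free involution $(z,w)\mapsto(z+\frac12,-w)$ of $(\mathbb C/\mathbb Z[i])^2$ preserves the parallel Lagrangian foliation on which $\operatorname{Re}z$ and $\operatorname{Re}w$ are constant. The quotient is a bielliptic surface.

### Part (2)

For a Riemannian Lagrangian foliation of a Kähler manifold, the distribution $\mathcal H=J\mathcal V$ is integrable with totally geodesic leaves. This is [P, Proposition 2.1], whose proof is local. Let $\Sigma$ be a leaf of $\mathcal H$. It is complete, since $M$ is.

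The form $\omega$ identifies $T\Sigma$ with the dual of the normal bundle of $\Sigma$. The dual of the Bott connection is therefore a flat connection $\nabla'$ on $T\Sigma$. For $X,Y$ tangent to $\mathcal H$ and $U$ tangent to $\mathcal V$, it is given by
$$\omega(\nabla'_XY,U)=X\omega(Y,U)-\omega(Y,[X,U]).$$
Put $E=\nabla'-\nabla$, where $\nabla$ is the Levi-Civita connection. Since $\nabla\omega=0$, we get $\omega(E_XY,U)=\omega(Y,\nabla_UX)$. Taking $U=JZ$ gives
$$g(E_XY,Z)=-g\big(\mathrm{II}(JY,JZ),X\big),$$
where $\mathrm{II}$ is the second fundamental form of $\mathcal F$. The leaves of $\mathcal F$ are Lagrangian and minimal, so this cubic form is totally symmetric and trace-free.

Split the equation $R^{\nabla'}=0$ into its symmetric and skew-symmetric parts. This shows that $\nabla E$ is totally symmetric and that
$$R^\Sigma(X,Y)=-[E_X,E_Y].$$
Taking a trace gives $\operatorname{Ric}^\Sigma(Y,Y)=|E_Y|^2\ge0$.

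These are the structure equations of an improper affine sphere, and we conclude as Calabi did [C]. Work in an orthonormal frame $e_i$ and write $E_i=E_{e_i}$. The symmetry of $\nabla E$ and the vanishing of the traces give
$$(\Delta_\Sigma E)_{abc}=\sum_i\big(R^\Sigma(e_i,e_a)\cdot E\big)_{ibc}.$$
Contract with $E_{abc}$. The first slot contributes $|\operatorname{Ric}^\Sigma|^2$, and each of the other two contributes $\frac12\sum|[E_i,E_a]|^2$. The same algebra appears in [P, §4]. With $f=|E|^2=\operatorname{tr}\operatorname{Ric}^\Sigma$, we obtain
$$\tfrac12\Delta_\Sigma f=|\nabla E|^2+|\operatorname{Ric}^\Sigma|^2+\sum_{i,a}|[E_i,E_a]|^2\ge\frac{f^2}{n}.$$

Let $r$ be the distance from a point $o\in\Sigma$. Since $\operatorname{Ric}^\Sigma\ge0$, we have $\Delta_\Sigma r^2\le2n$ in the barrier sense. The maximum principle applied to $(R^2-r^2)^2f$ on the ball of radius $R$ gives $f(o)\le C_nR^{-2}$. Letting $R\to\infty$ gives $E=0$.

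This holds on every leaf of $\mathcal H$, so $\mathrm{II}=0$ on $M$. The orthogonal distributions $\mathcal V$ and $\mathcal H$ are both totally geodesic, so $M$ is locally their Riemannian product. The $\mathcal H$-factor is flat because $E=0$. The $\mathcal V$-factor is flat because the curvature is $J$-invariant. Hence $g$ is flat. ∎
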